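\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{enumerate,amssymb,amsmath,amsthm,mathrsfs,a4wide}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\T}{\mathbf T^d}
\newcommand{\TN}{\mathbf T_N^d}
\newcommand{\cP}{\mathscr P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\WN}{\mathcal W_N}
\newcommand{\bW}{\mathbb W}
\newcommand{\sD}{\mathsf D}
\newcommand{\oD}{\overline{\mathsf D}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
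\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Transportation metrics for lattice gases]{Gromov--Hausdorff convergence of transportation metrics for lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling limit of the discrete transportation metric of a conservative lattice gas on the torus. For arbitrary positive finite-range exchange rates, in every dimension and at every density, the spaces of laws of particle configurations converge in the Gromov--Hausdorff sense. The limit is the $2$-Wasserstein space over a space of density profiles, which itself carries a transportation metric with nonlinear mobility. This mobility is obtained by maximising the variational formula for the conductivity over all translation invariant states. For the simple exclusion process it is strictly larger than the hydrodynamic mobility $a(1-a)$. We deduce that the entropic Ricci curvature of this process on large tori is negative and bounded away from zero, which disproves a conjecture of Fathi and Simon.
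\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every irreducible reversible Markov chain on a finite set is the gradient flow of the entropy for a transportation metric $\cW$ on the space of probability measures \cite{CHLZ12,Ma11,Mi11}. Convexity of the entropy along $\cW$-geodesics defines the entropic Ricci curvature of the chain \cite{EM12}. Gigli and Maas \cite{GM13} connected this geometry to classical optimal transport: for one random walker on the discrete torus, the rescaled metric converges to the $2$-Wasserstein metric.

Among the main applications of the theory are systems of many interacting particles and their hydrodynamic limits \cite{EFLS16,FS16}. For instance, the simple exclusion process converges to the heat equation, viewed as a gradient flow for the transportation metric with mobility
\[
\chi(a):=a(1-a)\;,
\]
see \cite{ADPZ13,FS16,KJZ19}. These results concern the evolutions. They do not say whether the metric spaces converge, nor whether the limit is the geometry seen by hydrodynamics. In this paper we prove that the metrics converge for all finite-range exchange dynamics with positive rates, and we identify the limit. It differs from the hydrodynamic geometry already for simple exclusion.

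To describe the setting, let $\TN=(\Z/N\Z)^d$ and $\T=\R^d/\Z^d$. Fix $m\in(0,1)$ and integers $k_N$ with $k_N/N^d\to m$, and let $\Omega_N$ be the set of configurations $\eta\in\{0,1\}^{\TN}$ with $k_N$ particles. Neighbouring sites exchange their contents at positive, translation invariant rates of finite range. The Kawasaki dynamics of the Ising model at any temperature is an example. Let $\WN=N^{-(d+2)/2}\cW$ be the rescaled transportation metric on $\cP(\Omega_N)$.

On the set $\cM_m$ of profiles $u:\T\to[0,1]$ with mean $m$ we consider the distance
\begin{equation}\label{eq:D}
\sD(u_0,u_1)^2:=\inf\bigg\{\int_0^1\!\!\int_{\T}f(u_t,j_t)\dd x\dd t\ :\ \partial_tu+\nabla\cdot j=0\bigg\}\;.
\end{equation}
The convex function $f$ is defined in Section \ref{sec:flows}. It is characterised by
\begin{equation}\label{eq:dual}
\sup_{j\in\R^d}\big\{2q\cdot j-f(a,j)\big\}=\sup_\mu\,\inf_g\,\sum_{i=1}^d\int\Big(q_i+\sum_{x\in\Z^d}\nabla_i(g\circ\tau_x)\Big)^2\dd\hat\mu_i\;,\qquad q\in\R^d\;.
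\end{equation}
Here $\mu$ ranges over the translation invariant states of density $a$ on $\{0,1\}^{\Z^d}$, $g$ ranges over local functions, $\tau_x$ is the shift, $\nabla_i$ is the increment under a jump from $0$ to $e_i$, and $\hat\mu_i$ is the logarithmic mean of the probability fluxes of this jump and its reverse. If $\mu$ is an equilibrium state, the infimum is the formula of Varadhan and Spohn for the conductivity \cite{Sp91,Va93}. In \eqref{eq:dual} all states compete.

\begin{theorem}\label{thm:main}
Let $d\ge1$, and let $\bW$ be the $2$-Wasserstein distance over the compact metric space $(\cM_m,\sD)$. As $N\to\infty$, the Gromov--Hausdorff limit of $(\cP(\Omega_N),\WN)$ exists and equals $(\cP(\cM_m),\bW)$. Moreover,
\begin{equation}\label{eq:conv}
\WN(\mu_0^N,\mu_1^N)\to\bW(P_0,P_1)
\end{equation}
whenever the laws of the empirical profile under $\mu_0^N$ and $\mu_1^N$ converge to $P_0$ and $P_1$.
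\end{theorem}

No gradient condition, mixing property or hydrodynamic limit is assumed. Our second result compares $\sD$ with the hydrodynamic distance $\sD_\chi$, defined by \eqref{eq:D} with $|j|^2/\chi(a)$ in place of $f(a,j)$.

\begin{theorem}\label{thm:ssep}
Let $d\geq1$ and consider the simple exclusion process, for which all rates equal $1$.
\begin{enumerate}[(i)]
\item For $0<a<1$ and $j\ne0$ we have $f(a,j)<|j|^2/\chi(a)$. Hence $\sD(u_0,u_1)<\sD_\chi(u_0,u_1)$ whenever $u_0\ne u_1$, and the limit in Theorem \ref{thm:main} is not isometric to the $2$-Wasserstein space over $(\cM_m,\sD_\chi)$.
\item There is $\kappa>0$ such that, for all large $N$, the entropic Ricci curvature of the process on $\Omega_N$ is smaller than $-\kappa$.
\end{enumerate}
\end{theorem}

The reason for (i) is that particles which keep apart obstruct each other less than independently placed ones, and optimal curves leave local equilibrium to exploit this. In dimension one the effective mobility is at least $\sin(\pi a)/\pi$, with equality if the logarithmic mean is replaced by the geometric mean (Proposition \ref{prop:sine}). We do not have a closed formula for the logarithmic mean. Part (ii) disproves the conjecture of Fathi and Simon \cite[Section 3]{FS16} that simple exclusion on the torus has non-negative curvature. In the diffusive time scale the curvature is below $-\kappa N^2$, so no uniform lower bound holds there. On the complete graph, by contrast, the curvature is positive \cite{EMT15}.

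The precise definitions are collected in Section \ref{sec:prel}. Section \ref{sec:plan} explains the plan of the proof of Theorem \ref{thm:main}, Section \ref{sec:est} provides the estimates, and Section \ref{sec:end} assembles them. Theorem \ref{thm:ssep} is proved in Section \ref{sec:ssep}.

\medskip
The theorem of \cite{GM13} has been extended to point clouds \cite{GT20}, finite volume meshes \cite{GKM20}, periodic graphs \cite{GKMP20,GKMP23} and stationary random graphs \cite{GK24}. Closest to the present work are \cite{GKM20,GKMP20,GKMP23}. They show that microscopic oscillations can lower the cost of transport even when the gradient flows converge, and our definition of $f$ is an infinite-dimensional analogue of the cell formula in \cite{GKMP23}. All these papers treat one particle on a graph embedded in a space of fixed dimension. Here the graph has exponentially many vertices, and the oscillations are correlations between particles. Distances of the form \eqref{eq:D} were introduced in \cite{DNS09,LM10}; a deterministic particle approximation in one dimension is given in \cite{DPR22}.

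\section{Preliminaries}\label{sec:prel}

\subsection{The transportation metric of a lattice gas}

Let $\Omega=\{0,1\}^{\Z^d}$ and $(\tau_x\eta)_y=\eta_{x+y}$. Configurations on $\TN$ are regarded as periodic elements of $\Omega$, and $\eta(B)$ denotes the number of particles in a set $B$. A function is \emph{local} if it depends on finitely many sites. A \emph{bond} is a pair $b=(x,x+e_i)$ of sites of $\Z^d$ or $\TN$. We write $\eta^b$ for the configuration with the contents of these sites exchanged, $\mu^b$ for the image of a measure $\mu$ under this exchange, and
\[
\nabla_bg(\eta):=g(\eta^b)-g(\eta)\;,\qquad E_b:=\{\eta_x=1,\ \eta_{x+e_i}=0\}\;.
\]
For $b=(0,e_i)$ the index $b$ is abbreviated to $i$.

Fix local functions $c_1,\dots,c_d$ with $0<c_-\le c_i\le c_+$, and put $c_b=c_i\circ\tau_x$ for $b=(x,x+e_i)$. The lattice gas is the Markov chain on $\Omega_N$ with generator $\sum_bc_b\nabla_b$. Throughout, $N$ is large compared with the range of the rates.

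We also fix a continuous, concave, positively $1$-homogeneous function $\theta$ on $\R_+^2$ such that
\[
\min(s,t)\le\theta(s,t)\le\tfrac12(s+t)\;.
\]
The case discussed in the introduction is the logarithmic mean $\theta(s,t)=(s-t)/(\log s-\log t)$, but Theorem \ref{thm:main} holds for every such $\theta$. Set $\Phi(z,s,t):=z^2/\theta(s,t)$, where $0/0=0$ and $z^2/0=\infty$ for $z\neq0$. This function is lower semicontinuous, convex and $1$-homogeneous, hence subadditive. It is non-increasing in $s$ and $t$.

A \emph{flow} on $\Omega_N$ is a family $J=(J_b)$ of real functions, with $J_b$ vanishing outside $E_b$. Its divergence, and its action relative to a non-negative measure $\mu$, are
\begin{align*}
\dive J(\eta)&:=\sum_b\big(J_b(\eta)-J_b(\eta^b)\big)\;,\\
\cA_N(\mu,J)&:=\frac1{N^d}\sum_b\sum_{\eta\in E_b}\Phi\big(J_b(\eta),\,c_b(\eta)\mu(\eta),\,c_b(\eta^b)\mu(\eta^b)\big)\;.
\end{align*}

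\begin{definition}[The distance $\WN$]
For $\mu_0,\mu_1\in\cP(\Omega_N)$, $\WN(\mu_0,\mu_1)^2$ is the infimum of $\int_0^1\cA_N(\mu_t,J_t)\dd t$ over all absolutely continuous curves $(\mu_t)$ from $\mu_0$ to $\mu_1$ and integrable flows $(J_t)$ such that
\begin{equation}\label{eq:ce}
\ddt\mu_t+N\dive J_t=0\;.
\end{equation}
\end{definition}

For reversible rates and the logarithmic mean, $N^{(d+2)/2}\WN$ is the metric $\cW$ of \cite{EM12,Ma11}, written in terms of measures instead of densities. Reversibility plays no role in Theorem \ref{thm:main}. Concatenating curves gives the triangle inequality. Superposing them shows that $\WN^2$ is jointly convex, and in particular
\begin{equation}\label{eq:coupling}
\WN(\mu,\nu)^2\le\E\,\WN(\delta_\eta,\delta_\zeta)^2
\end{equation}
for every coupling $(\eta,\zeta)$ of $\mu$ and $\nu$.

\subsection{Stationary flows and the effective cost}\label{sec:flows}

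\begin{definition}[Stationary flows]
A stationary flow $(\mu,J)$ consists of a translation invariant $\mu\in\cP(\Omega)$ and finite signed measures $J_i$ concentrated on $E_i$, $i=1,\dots,d$, such that
\begin{equation}\label{eq:divfree}
\sum_{i=1}^d\int\sum_{x\in\Z^d}\nabla_i(g\circ\tau_x)\dd J_i=0\qquad\text{for all local }g\;.
\end{equation}
Its density is $\mu(\eta_0=1)$, its current is $(J_1(\Omega),\dots,J_d(\Omega))$, and its action is
\[
\cA(\mu,J):=\sum_{i=1}^d\int_{E_i}\Phi\big(\mathrm dJ_i,\,\mathrm d(c_i\mu),\,\mathrm d(c_i\mu)^i\big)\;.
\]
\end{definition}

The integral is computed using densities with respect to any dominating measure. By Jensen's inequality it does not increase when one Markov kernel is applied to all three measures. By martingale convergence and Fatou's lemma it is the supremum, over finite $\Lambda\subset\Z^d$, of the corresponding finite sums for the marginals on $\{0,1\}^\Lambda$. In particular $\cA$ is weakly lower semicontinuous. For $b=(x,x+e_i)$ define $J_b$ by $\int g\circ\tau_x\dd J_b=\int g\dd J_i$. Then \eqref{eq:divfree} reads $\sum_b\int\nabla_bg\dd J_b=0$.

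\begin{definition}[The effective cost]
For $a\in[0,1]$ and $j\in\R^d$, $f(a,j)$ is the infimum of the actions of stationary flows with density $a$ and current $j$.
\end{definition}

\begin{lemma}\label{lem:f}
The function $f$ is convex and lower semicontinuous, $f(a,sj)=s^2f(a,j)$ for $s\ne0$, and
\begin{equation}\label{eq:fbounds}
\frac{|j|^2}{2c_+\chi(a)}\le f(a,j)\le\frac{|j|^2}{c_-\chi(a)}\;.
\end{equation}
\end{lemma}

\begin{proof}
Convexity and homogeneity are inherited from $\Phi$. Let $\hat\mu_i$ be the measure $\theta(c_i\mu,(c_i\mu)^i)$ on $E_i$. Translation invariance gives $\mu^i(E_i)=\mu(E_i)$, so $\hat\mu_i(E_i)\le c_+\mu(E_i)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\cA(\mu,J)\ge\sum_i\frac{|J_i|(\Omega)^2}{c_+\mu(E_i)}\;.
\end{equation}
As $\mu(E_i)\le\min(a,1-a)\le2\chi(a)$, the lower bound follows. It also follows that sublevel sets of $\cA$ are weakly compact, so $f$ is lower semicontinuous.

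For $0<a<1$ let $\nu_a$ be the Bernoulli product measure and $J_i=j_i\,\nu_a(\,\cdot\,|E_i)$. For local $g$ and $b=(x,y)$ we have $\int\nabla_bg\dd\nu_a(\,\cdot\,|E_b)=D_y-D_x$, where $D_x=\nu_a(g|\eta_x=1)-\nu_a(g|\eta_x=0)$. The sum over bonds telescopes, so this \emph{Bernoulli flow} is stationary. Its action is at most $|j|^2/(c_-\chi(a))$. For $a\in\{0,1\}$ use $J=0$.
\end{proof}

\begin{remark}
For fixed $\mu$, the stationary flows of finite action are given by $J_i=v_i\hat\mu_i$, where $v\in\bigoplus_iL^2(\hat\mu_i)$ is orthogonal to all vectors $(\sum_x\nabla_i(g\circ\tau_x))_i$. The action is $\|v\|^2$. The supremum of $2\langle q,v\rangle-\|v\|^2$ over such $v$ is the squared distance from the constant $q$ to the span of these vectors. Taking the supremum over $\mu$ gives \eqref{eq:dual}.
\end{remark}

\subsection{The limit space}

Let $\cM$ be the set of measurable $u:\T\to[0,1]$, with the weak$^*$ topology of $L^\infty$. It is compact and metrisable, and $\cM_m$ is a closed subset. In \eqref{eq:D} we take $j\in L^2$, and the continuity equation and its boundary values are understood weakly.

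\begin{lemma}\label{lem:D}
The infimum in \eqref{eq:D} is attained, and $\sD$ is a metric which induces the topology of $\cM_m$. The same is true for $\sD_\chi$.
\end{lemma}

\begin{proof}
Since $f\ge c|j|^2$, the direct method gives minimisers, and $\sD(u,v)\ge c'\|u-v\|_{H^{-1}}$ for some $c'>0$. Symmetry and the triangle inequality follow from the homogeneity of $f$. For $s\in(0,1]$ let $u^s=(1-s)u+sm$, so that $\chi(u^s)\ge s\chi(m)$. By \eqref{eq:fbounds}, the curve $t\mapsto u^{st^2}$ with current $2st\nabla\Delta^{-1}(u-m)$ gives $\sD(u,u^s)\le C\sqrt s$. Linear interpolation gives $\sD(u^s,v^s)\le Cs^{-1/2}\|u-v\|_{H^{-1}}$. Therefore $\sD(u,v)\le C\|u-v\|_{H^{-1}}^{1/2}$, and the $H^{-1}$ distance induces the topology of $\cM_m$. The argument applies equally to $\sD_\chi$.
\end{proof}

The \emph{empirical profile} of $\eta\in\Omega_N$ is the element of $\cM$ which equals $\eta_x$ on $(x+[0,1)^d)/N$. We write $\eta^N\to u$ if the profiles converge to $u$, and $\mu^N\to P$ if the law of the profile under $\mu^N\in\cP(\Omega_N)$ converges weakly to $P$. Every $u\in\cM_m$ is the limit of a sequence $\eta^N\in\Omega_N$. All statements about such sequences also apply to subsequences.

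\section{Proof of the main result}

\subsection{Tools and plan of the proof}\label{sec:plan}

For an integer $K\le N$, divide $\T$ into $K^d$ half-open cubes of side $1/K$, called \emph{cells}. The sites $x$ for which $x/N$ lies in a given cell $\tilde B$ form a \emph{$K$-box} $B\subseteq\TN$. Our first observation is that changing the microscopic arrangement of the particles costs almost nothing.

\begin{lemma}\label{lem:sort}
There is $C=C(d,c_-)$ such that for all $K\le N$ and every coupling $(\eta,\zeta)$ of $\mu,\nu\in\cP(\Omega_N)$,
\[
\WN(\mu,\nu)^2\le\frac C{K^2}+\frac{CK^d}{N^d}\,\E\max_B|\eta(B)-\zeta(B)|\;,
\]
the maximum being over $K$-boxes. Moreover $\WN(\mu,\nu)^2\le C\|\mu-\nu\|_{\ell^1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:coupling} it suffices to prove the first bound for Dirac masses; the second then follows from the case $K=1$ and a maximal coupling.

A \emph{round} is a simultaneous exchange across pairwise disjoint bonds. A round involving at most $n$ bonds moves a Dirac mass by at most $CN^{-1}(n/N^d)^{1/2}$. Indeed, discard the bonds whose two sites agree, and let $\mu_t$ be the law obtained by performing each remaining exchange independently with probability $p=\sin^2(\pi t/2)$. The flow across one bond is $\pm\dot p/N$ times the law of the other exchanges. It contributes at most $N^{-d-2}\dot p^2/(c_-\min(p,1-p))\le CN^{-d-2}$ to the action.

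We use two classical facts on routing \cite{ACG94}, \cite[Section 5.3.4]{Kn98}. First, a permutation of a product of $d$ finite sets is a composition of $2d-1$ permutations, each acting along the lines in one coordinate direction. Second, odd--even transposition sort realises any permutation of an interval of $\ell$ sites in $\ell$ rounds, and it exchanges two items only if the permutation reverses their order.

If $\eta(B)=\zeta(B)$ for all $K$-boxes, we work in all boxes in parallel and pass from $\eta$ to $\zeta$ in $CN/K$ rounds. Thus $\WN(\delta_\eta,\delta_\zeta)\le C/K$. For $K=1$ this bounds the diameter.

If $\eta$ and $\zeta$ agree outside a product set $S\subseteq\{0,\dots,N-1\}^d$, they differ by a permutation of $S$. Factorise it, extend each factor by the identity, and sort along full lattice lines. Two fixed points of a factor are never exchanged with each other, so each round involves at most $|S|$ bonds. Thus $\WN(\delta_\eta,\delta_\zeta)\le C(|S|/N^d)^{1/2}$.

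In general, let $s$ be the least non-negative integer with $s^d\ge\max_B|\eta(B)-\zeta(B)|$. If $s>\lfloor N/K\rfloor$, the diameter bound suffices. Otherwise let $S$ be the union of the cubes of side $s$ in the lower corners of the boxes. This is a product set with $(Ks)^d$ elements. Rearrange $\eta$ and $\zeta$ within each box so that they agree outside $S$, by placing $\min\{\eta(B),\zeta(B),|B|-s^d\}$ particles in $B\setminus S$. The two special cases now give the result.
\end{proof}

\begin{definition}[The upper limit $\oD$]
For $u,v\in\cM_m$ choose $\eta^N\to u$ and $\zeta^N\to v$, and set $\oD(u,v):=\limsup_N\WN(\delta_{\eta^N},\delta_{\zeta^N})$.
\end{definition}

By Lemma \ref{lem:sort}, $\oD$ does not depend on the sequences and is a continuous pseudometric on $\cM_m$.

\begin{definition}[Regular flows]
A stationary flow $(\mu,J)$ of finite action and density $a$ is regular if
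\begin{enumerate}
\item[(R1)] the image of $\mu$ under the flip $\eta_0\mapsto1-\eta_0$ is bounded by a constant times $\mu$;
\item[(R2)] the average of $\eta$ over $[-L,L]^d$ tends to $a$ as $L\to\infty$, $\mu$-almost surely.
\end{enumerate}
\end{definition}

By (R1), $0<a<1$, all cylinder sets have positive measure, and $\mu^b$ is comparable with $\mu$. Consequently
\begin{equation}\label{eq:harm}
\sup_b\bigg\{\int\Big(\frac{\mathrm dJ_b}{\mathrm d\mu}\Big)^2\dd\mu+\int\Big(\frac{\mathrm dJ_b}{\mathrm d\mu^b}\Big)^2\dd\mu^b\bigg\}<\infty\;.
\end{equation}
By (R2) and tiling, $\eta(B)=a|B|+o(N^d)$ in $L^2(\mu)$, uniformly over rectangular boxes $B$ with sides at most $N$.

\medskip
We can now describe the proof. The lower bound in \eqref{eq:conv} is Proposition \ref{prop:lower}. There we average a curve over translations near a macroscopic point, as in the entropy method of \cite{GPV88}, and find a stationary flow in the limit.

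The upper bound reduces to $\oD\le\sD$. We show that $f$ is generated by regular flows (Lemma \ref{lem:regular}). The regularisation is an independent noise at each site, which plays the part of the heat flow in \cite{GM13}. A smooth macroscopic curve can then be replaced by one which is described by regular flows on a family of cubes of almost full volume (Lemma \ref{lem:laminate}).

The main difficulty is to glue these flows, since they inject particles at the faces of their cubes at random rates. In Proposition \ref{prop:glue} we surround the cubes by small, uniformly stirred reservoirs. The currents need not be ergodic, so the contents of the reservoirs can drift in a random direction. We prevent this by resampling the cubes at short macroscopic intervals, which is free by Lemma \ref{lem:sort}. The reservoirs also become correlated with the cubes, which could raise the action. A dissipation estimate shows that this increase is negligible.

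\subsection{Estimates}\label{sec:est}

We begin with the lower bound. Its second part will be used in Section \ref{sec:ssep}.

\begin{proposition}\label{prop:lower}
Let $(\mu_t^N,J_t^N)$ solve \eqref{eq:ce}, with $\mu_0^N\to P_0$ and $\mu_1^N\to P_1$. Then
\[
\liminf_{N\to\infty}\int_0^1\cA_N(\mu_t^N,J_t^N)\dd t\ge\bW(P_0,P_1)^2\;.
\]
If all rates equal $1$ and
\begin{equation}\label{eq:loceq}
\frac1{N^d}\int_0^1\sum_b\|\mu_t^N-(\mu_t^N)^b\|_{\ell^1}\dd t\to0\;,
\end{equation}
the same bound holds with the Wasserstein distance over $(\cM_m,\sD_\chi)$.
\end{proposition}

\begin{proof}
We may assume that the actions converge to a finite limit $A_\infty$. By Cauchy--Schwarz,
\begin{equation}\label{eq:mass}
\int_0^1\sum_{b,\eta}|J^N_{t,b}(\eta)|\dd t=O(N^d)\;.
\end{equation}
Fix a Fej\'er kernel $\phi\ge0$ on $\T$, and let $H$ be the finite-dimensional space of real trigonometric polynomials with the same frequencies. Put
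\[
\phi_x:=N^{-d}\phi(\cdot-x/N)\;,\qquad U_\eta:=\sum_x\eta_x\phi_x\;.
\]
For large $N$ we have $\sum_x\phi_x=1$, so $U_\eta$ lies in the compact set $H\cap\cM$. Note that $U_{\eta^b}-U_\eta=O(N^{-d-1})$.

For a continuous function $G$ on $[0,1]\times H$ and $z\in\T$, define measures on $\Omega$ by
\begin{align*}
\int g\dd\mu^N_{G,z}&:=\int_0^1\sum_{x,\eta}\phi_x(z)\,G(t,U_\eta)\,g(\tau_x\eta)\,\mu_t^N(\eta)\dd t\;,\\
\int g\dd J^N_{G,z,i}&:=\int_0^1\sum_{x,\eta}\phi_x(z)\,G(t,U_\eta)\,g(\tau_x\eta)\,J^N_{t,(x,x+e_i)}(\eta)\dd t\;.
\end{align*}
Let $A_z^N(G)$ be obtained from $\int_0^1\cA_N(\mu^N_t,J^N_t)\dd t$ by replacing the factor $N^{-d}$ in the term indexed by $(x,x+e_i)$ and $\eta$ with $\phi_x(z)G(t,U_\eta)$.

As functionals of $G$, the quantities $\mu^N_{G,z}(\Omega)$, $(J^N_{G,z,i}(\Omega))_i$ and $A^N_z(G)$ are uniformly bounded measures on $[0,1]\times(H\cap\cM)$. The first does not depend on $z$, and the others are trigonometric polynomials in $z$ of fixed degree. Along a subsequence they converge weakly, for all $z$, to measures $P$, $\mathbf J_z$ and $A_z$. We have $\int_{\T}A_z(1)\dd z=A_\infty$.

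\smallskip
\noindent{\bf Step 1: The local limits are stationary flows.}
Fix $z$ and a smooth $G>0$, and let $(\mu,J)$ be a weak limit point of $(\mu^N_{G,z},J^N_{G,z})$. The measure $\mu$ is translation invariant because $\sum_x|\phi_{x+e_i}(z)-\phi_x(z)|=O(1/N)$. Given a local $g$, test \eqref{eq:ce} with
\[
\psi(t,\eta)=G(t,U_\eta)\sum_y\phi_y(z)g(\tau_y\eta)\;.
\]
Both $\psi$ and $\partial_t\psi$ are bounded, so $\int_0^1\sum_{b,\eta}J^N_{t,b}\nabla_b\psi\dd t=O(1/N)$. For $b=(x,x+e_i)$,
\[
\nabla_b\psi(t,\eta)=\phi_x(z)G(t,U_\eta)\Big(\sum_{y\in\Z^d}\nabla_i(g\circ\tau_y)\Big)(\tau_x\eta)+O(N^{-d-1})\;.
\]
Together with \eqref{eq:mass} this gives \eqref{eq:divfree}.

Next, fix a large finite $\Lambda\subset\Z^d$. Group the terms of $A^N_z(G)$ according to $i$ and the restriction of $\tau_x\eta$ to $\Lambda$, and use homogeneity and subadditivity of $\Phi$. As $G(t,U_{\eta^b})-G(t,U_\eta)\to0$ uniformly, the three arguments of $\Phi$ converge to the marginals of $J_i$, $c_i\mu$ and $(c_i\mu)^i$. Lower semicontinuity gives $\cA(\mu,J)\le A_z(G)$. Dividing by the mass $P(G)$ of $\mu$, we find
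\begin{equation}\label{eq:local}
f\bigg(\frac{P(G\,U(z))}{P(G)},\frac{\mathbf J_z(G)}{P(G)}\bigg)\le\frac{A_z(G)}{P(G)}\;,
\end{equation}
where $U$ denotes the variable in $H$.

\smallskip
\noindent{\bf Step 2: The macroscopic action.}
If $\alpha+\beta a+q\cdot j\le f(a,j)$ for all $(a,j)$, then \eqref{eq:local} gives the inequality of measures
\[
(\alpha+\beta U(z))P+q\cdot\mathbf J_z\le A_z\;.
\]
Every $q\in\R^d$ occurs in such a minorant, by \eqref{eq:fbounds}. Hence $\mathbf J_z\ll P$, and we can write $\mathbf J_z=j(t,U)(z)\,P$ with $j(t,U)\in H^d$. Since $f$ is a countable supremum of affine functions, integration in $z$ yields
\begin{equation}\label{eq:macro}
\int\!\!\int_{\T}f\big(U(z),j(t,U)(z)\big)\dd z\dd P(t,U)\le A_\infty\;.
\end{equation}

\smallskip
\noindent{\bf Step 3: Superposition.}
For $b=(x,x+e_i)$ and $\eta\in E_b$ we have $N(U_{\eta^b}-U_\eta)=-\partial_i\phi_x+O(N^{-d-1})$. Test \eqref{eq:ce} with $G(t,U_\eta)$ for smooth $G$ and use \eqref{eq:mass}. In the limit, $P$ solves the continuity equation on $H$ with the square integrable velocity $-\nabla\cdot j(t,U)$. Its initial and final values are the images $P_0^\phi$, $P_1^\phi$ of $P_0$, $P_1$ under $u\mapsto\phi*u$.

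By the superposition principle \cite[Theorem 8.2.1]{AGS08}, the time marginals of such a solution are the laws of a random integral curve of the velocity field. Almost every such curve is admissible in \eqref{eq:D}. Thus \eqref{eq:macro} gives $\bW(P_0^\phi,P_1^\phi)^2\le A_\infty$. Let the degree of $\phi$ tend to infinity and apply Lemma \ref{lem:D}.

Finally, under \eqref{eq:loceq} the measure $\mu$ of Step 1 is invariant under all exchanges. After normalisation it is a mixture of Bernoulli measures by de Finetti's theorem, so $\mu(E_i)\le\chi(a)$, where $a$ is its density. By \eqref{eq:CS}, inequality \eqref{eq:local} then holds for the convex function $|j|^2/\chi(a)$. Steps 2 and 3 are unchanged.
\end{proof}

The next two lemmas prepare the upper bound.

\begin{lemma}\label{lem:regular}
For $0<a<1$ and $j\in\R^d$, $f(a,j)$ is the infimum of $\sum_l\lambda_l\cA(\mu^l,J^l)$ over all finite convex combinations of regular flows $(\mu^l,J^l)$ with mean density $a$ and mean current $j$.
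\end{lemma}

\begin{proof}
This infimum is convex in $(a,j)$ and at least $f$. It is finite because Bernoulli flows are regular, so it has a supporting affine function at every point of $(0,1)\times\R^d$. It therefore suffices to show the following: if an affine function of density and current is bounded by the action for all regular flows, then this holds for all stationary flows $(\mu,J)$ of finite action.

Suppose first that (R1) holds. Then $J_i=v_i\mu$ for some functions $v_i$. Let $a_L(\eta)$ be the average of $\eta$ over $[-L,L]^d$, and $\bar a=\limsup_La_L$. This function is invariant under translations and finite modifications, and $a_L\to\bar a$ almost surely by the ergodic theorem. Apply \eqref{eq:divfree} to $g\cdot h(a_L)$, with $g$ local and $h$ smooth. The increments $\nabla_bh(a_L)$ are $O(L^{-d})$ and vanish for all but $O(L^{d-1})$ bonds. Letting $L\to\infty$ gives
\[
\sum_b\int h(\bar a)\nabla_bg\dd J_b=0\;.
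\]
Let $\mu^s$ be the conditional law of $\mu$ given $\bar a=s$, and $J_i^s=v_i\mu^s$. Since countably many $g$ span the local functions, $(\mu^s,J^s)$ is a stationary flow for almost every $s$. By the invariance of $\bar a$, the measures $\mu^s$ and $\mu$ have the same Radon--Nikodym derivatives under flips and exchanges. Hence almost all $(\mu^s,J^s)$ are regular, and their densities, currents and actions average to those of $(\mu,J)$. This proves the assertion under (R1).

In general, let $T$ be the Markov kernel which, independently at each site and with probability $\eps$, replaces the content by a fair coin. Let $T^\Lambda$ act in this way outside $\Lambda$ only. The one-site kernel has determinant $1-\eps$, and therefore
\[
\nabla_b(Tg)=(1-\eps)\,T^b(\nabla_bg)\qquad\text{on }E_b\;.
\]
It follows that $\mu'=\mu T$ and $J_b'=(1-\eps)J_bT^b$ form a stationary flow. It satisfies (R1), and its density and current tend to those of $(\mu,J)$ as $\eps\to0$.

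To bound its action, take $b=(0,e_i)$ and a finite set $\Lambda\supseteq b$ which determines $c_i$. Since $\mu'\ge(1-\eps)^2\mu T^b$, the $i$-th term of the action is at most that of the pair $(\mu T^b,J_iT^b)$. Write $T^b=pT^\Lambda+(1-p)T'$, where $p=(1-\eps)^{|\Lambda|-2}$ and $T'$ is a Markov kernel acting outside $b$. The kernel $T^\Lambda$ commutes with multiplication by $c_i$, while $c_i(\mu T')\ge(c_-/c_+)(c_i\mu)T'$. Convexity and Jensen's inequality give $\cA(\mu',J')\le(1+C\eps)\cA(\mu,J)$. Now let $\eps\to0$.
\end{proof}

\begin{lemma}\label{lem:laminate}
Let $(u,j)$ be a smooth solution of $\partial_tu+\nabla\cdot j=0$ on $[0,1]\times\T$ with $0<u<1$, and let $\eps>0$. There exist $\delta>0$ and $M<\infty$ such that for every $\gamma>0$ we can find a smooth solution $(u',j')$ and finitely many disjoint closed cubes $R\subset(0,1)^{1+d}$ with rational vertices, with the following properties.
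\begin{enumerate}[(i)]
\item $u'_0=u_0$, $u'_1=u_1$, $2\delta\le u'\le1-2\delta$ and $|j'|\le M$.
\item On each $R$, $(u',j')$ equals the density and current of a regular flow $(\mu^R,J^R)$.
\item $\sum_R|R|\ge1-\gamma$ and $\sum_R|R|\,\cA(\mu^R,J^R)\le\iint f(u,j)+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the standard lamination of divergence-free fields, cf.\ \cite{FM99}. The field $w=(u,j)$ is divergence-free in the variable $z=(t,x)$. It remains so if we add the divergence of an antisymmetric matrix field.

The function $f$ is continuous on the strip $(0,1)\times\R^d$. Apply Lemma \ref{lem:regular} at the vertices of a fine triangulation of a neighbourhood of the range of $w$. This gives a finite family of regular flows such that every value $y$ of $w$ is a convex combination of their density--current vectors, with mean action at most $f(y)+\eps/2$. The convex hull $Y$ of these vectors is a compact subset of the strip. Choose $\delta$ and $M$ so that the bounds in (i) hold on a neighbourhood of $Y$.

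Divide $(0,1)^{1+d}$ into cubes of side $r$. On a cube with centre $z_0$, the Poincar\'e lemma gives $w-w(z_0)=\nabla\cdot S$, with $S$ smooth, antisymmetric and $O(r^2)$. Subtract $\nabla\cdot(\psi S)$ from $w$, where the cutoff $\psi$ is supported in the cube and equals $1$ on a concentric cube of relative volume close to $1$. For a fixed shape of the cutoff this changes $w$ by $O(r)$, and the new field equals $w(z_0)$ on the smaller cube.

Now suppose that the field equals $\lambda y_1+(1-\lambda)y_2$ on some cube, with $y_1,y_2\in Y$. Let $y=y_1-y_2$ and choose a unit vector $\omega\perp y$ in $\R^{1+d}$. Let $h$ be smooth and $1$-periodic with $-\lambda\le h'\le1-\lambda$, such that $h'=1-\lambda$ and $h'=-\lambda$ on intervals of lengths close to $\lambda$ and $1-\lambda$. With a cutoff $\psi$ as before, add
\[
\nabla\cdot\Big(\psi\,\frac{h(n\,\omega\cdot z)}n\,(y\otimes\omega-\omega\otimes y)\Big)=\psi\,h'(n\,\omega\cdot z)\,y+O(1/n)\;.
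\]
The error term vanishes where $\psi=1$. The new field stays within $O(1/n)$ of the segment $[y_1,y_2]$. It equals $y_1$ and $y_2$ on open sets of relative volumes close to $\lambda$ and $1-\lambda$. Almost exhaust these sets by disjoint closed rational cubes.

By induction on the number of terms, any finite convex combination can be realised in this way, with arbitrarily small errors in the weights. Do this for each value $w(z_0)$. For small $r$, (iii) follows from the convergence of Riemann sums.
\end{proof}

We come to the central estimate.

\begin{proposition}\label{prop:glue}
Let $u_0,u_1\in\cM_m$ take values in $[2\delta,1-2\delta]$, and let $j$ be a smooth vector field with $u_1-u_0+\nabla\cdot j=0$. Let $\cQ$ be a finite family of disjoint closed cubes in $(0,1)^d$ with rational vertices. Suppose that for each $Q\in\cQ$ there is a regular flow $(\mu^Q,J^Q)$ such that, on $Q$, both $u_0$ and $u_1$ equal its density and $j$ equals its current. Then
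\begin{equation}\label{eq:glue}
\oD(u_0,u_1)^2\le\sum_{Q\in\cQ}|Q|\,\cA(\mu^Q,J^Q)+C_\delta\|j\|_\infty^2\,\Big(1-\sum_{Q\in\cQ}|Q|\Big)\;,
\end{equation}
where $C_\delta$ depends only on $\delta$, $d$ and $c_-$.
\end{proposition}

\begin{proof}
Take a large $K$ such that every $Q$ is, up to its boundary, a union of cells. Take a time step $h$ with $1/h$ an integer. We shall let $N\to\infty$, then $h\to0$, and finally $K\to\infty$. Unless stated otherwise, constants may depend on the data and on $K$, but not on $h$ or $N$.

Let $\Lambda_Q$ be the union of the $K$-boxes corresponding to $Q$, and put $\Lambda=\bigcup_Q\Lambda_Q$ and $X=\{0,1\}^\Lambda$. The other $K$-boxes are called \emph{reservoirs}, and their collection is denoted by $\cR$. A bond is \emph{active} if it is not contained in a single reservoir. An active bond $b$ is \emph{interior} if $b$ and the sites determining $c_b$ lie in one $\Lambda_Q$. The other active bonds are \emph{boundary bonds}; there are $O(N^{d-1})$ of them.

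For an active bond $b=(x,y)$, let $X_b$ be the set of $\xi\in X$ such that $\xi_x=1$ if $x\in\Lambda$, and $\xi_y=0$ if $y\in\Lambda$. A jump from $x$ to $y$ changes $\xi\in X_b$ into a configuration $\xi^b\in X$, and changes the vector of particle numbers of the reservoirs by some $z_b\in\Z^\cR$.

\smallskip
\noindent{\bf Step 1: Reduction of the reservoirs to their particle numbers.}
Put
\[
\overline\Sigma:=\Big\{(\xi,n)\in X\times\Z^\cR:\ \xi(\Lambda)+\sum_Bn_B=k_N\Big\}\;,
\]
and let $\Sigma$ be the subset on which $\delta\le n_B/|B|\le1-\delta$ for all $B\in\cR$. For $\sigma=(\xi,n)$ with $\xi\in X_b$ write $\sigma^b=(\xi^b,n+z_b)$. A \emph{reduced flow} $F$ assigns a number $F_b(\sigma)$ to each active $b$ and each such $\sigma$, and vanishes unless $\sigma,\sigma^b\in\Sigma$. Set $F_b^{\rm in}(\sigma^b)=F_b(\sigma)$, with $F_b^{\rm in}=0$ at all other states, and $\dive F=\sum_b(F_b-F_b^{\rm in})$. For a non-negative measure $p$ on $\Sigma$ define
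\[
\tilde\cA(p,F):=\sum_{b,\sigma}\Phi_{b,\xi}\big(F_b(\sigma),p(\sigma),p(\sigma^b)\big)\;,
\]
where
\[
\Phi_{b,\xi}(z,s,t):=\begin{cases}N^{-d}\,\Phi\big(z,c_b(\xi)s,c_b(\xi^b)t\big)\;,&b\text{ interior}\;,\\[2pt] C_0K^{-1}N^{1-d}\,z^2/\min(s,t)\;,&b\text{ a boundary bond}\;.\end{cases}
\]
For $\sigma\in\Sigma$ let $\nu_\sigma$ be the uniform law on the configurations which equal $\xi$ on $\Lambda$ and have $n_B$ particles in each reservoir. Put $Lp=\sum_\sigma p(\sigma)\nu_\sigma$. We claim that, for a suitable $C_0=C_0(\delta,d,c_-)$, there is a linear map $F\mapsto\bar F$ to flows on $\Omega_N$ such that
\begin{equation}\label{eq:lift}
\dive\bar F=L\dive F\;,\qquad\cA_N(Lp,\bar F)\le\tilde\cA(p,F)\;.
\end{equation}

On active bonds set $\bar F_b=\sum_\sigma F_b(\sigma)\nu_\sigma(\,\cdot\,|E_b)$. The exchange across $b$ maps $\nu_\sigma(\,\cdot\,|E_b)$ to $\nu_{\sigma^b}(\,\cdot\,|E_b')$, where $E_b'=\{\eta_x=0,\eta_y=1\}$. Both conditioning events have probability at least $\delta^2$, and probability one if $b$ is interior. Thus interior bonds contribute equally to the two actions. A boundary bond contributes to $\cA_N$ at most
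\begin{equation}\label{eq:bdcost}
\frac1{c_-\delta^2N^d}\sum_\sigma\frac{F_b(\sigma)^2}{\min(p(\sigma),p(\sigma^b))}\;.
\end{equation}
The bonds inside the reservoirs must supply the remaining divergence $\sum_\sigma g_\sigma\nu_\sigma$, where
\[
g_\sigma=\sum_bF_b(\sigma)\Big(1-\frac{\one_{E_b}}{\nu_\sigma(E_b)}\Big)-\sum_bF^{\rm in}_b(\sigma)\Big(1-\frac{\one_{E'_b}}{\nu_\sigma(E'_b)}\Big)
\]
and terms with zero coefficient are omitted.

Write $a_B=n_B/|B|$. The two sites of an active bond are independent under $\nu_\sigma$. Each fraction in $g_\sigma$ is therefore a product $\alpha\beta$ of two factors, which equal $1$ for a site in $\Lambda$, and $\eta_y/a_B$ or $(1-\eta_y)/(1-a_B)$ for a site $y$ in a reservoir $B$. From $1-\alpha\beta=(1-\alpha)+\alpha(1-\beta)$ we obtain
\[
g_\sigma=\sum_{B\in\cR}\sum_{y\in B}s_y\,(\eta_y-a_B)\;,\qquad|s_y|\le\delta^{-2}\sum_{\text{active }b\ni y}\big(|F_b(\sigma)|+|F_b^{\rm in}(\sigma)|\big)\;.
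\]
For $y\in B$, the coefficient $s_y$ depends only on $\sigma$ and the configuration outside $B$. It vanishes unless $y$ lies on the boundary $\partial B$.

Let $\bar s$ be the mean of $s$ over $B$. Let $\psi$ be the mean-zero solution of $-\Delta_B\psi=s-\bar s$, where $\Delta_B$ is the graph Laplacian of $B$, and put $\mathcal E=\sum_{(x,y)\subset B}(\psi(x)-\psi(y))^2$. The discrete trace and Poincar\'e inequalities give $\sum_{\partial B}\psi^2\le C(d)(N/K)\mathcal E$. Since $\mathcal E=\sum_{\partial B}s\psi$, it follows that
\begin{equation}\label{eq:trace}
\mathcal E\le C(d)\frac NK\sum_{y\in\partial B}s_y^2\;.
\end{equation}
For a bond $b=(x,y)$ in $B$ and $\eta\in E_b$ in the support of $\nu_\sigma$, set $\bar F_b(\eta)=(\psi(x)-\psi(y))\nu_\sigma(\eta)$. Exchanges in $B$ preserve $\nu_\sigma$ and $\psi$. These bonds thus have total divergence
\[
\nu_\sigma\sum_{(x,y)\subset B}(\eta_x-\eta_y)(\psi(x)-\psi(y))=\nu_\sigma\sum_{y\in B}\eta_y(s_y-\bar s)=\nu_\sigma\sum_{y\in B}s_y(\eta_y-a_B)\;,
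\]
as required. Their contribution to the action is at most $N^{-d}\sum_\sigma\nu_\sigma(\mathcal E)/(c_-p(\sigma))$. Summing \eqref{eq:trace} over the reservoirs and adding \eqref{eq:bdcost} proves \eqref{eq:lift}.

\smallskip
\noindent{\bf Step 2: A divergence-free flow on $X$.}
Let $\mu$ be the product over $Q$ of the marginals of $\mu^Q$ on $\Lambda_Q$. It is strictly positive. For an active bond $b$ meeting $\Lambda_Q$, let $J_b$ be the same product with the factor $\mu^Q$ replaced by $J_b^Q$. If $b$ joins two reservoirs in direction $i$, let $J_b$ be $\mu$ times the mean of $j_i$ over the common face of their cells; in this case $\xi^b=\xi$. By \eqref{eq:divfree},
\begin{equation}\label{eq:balance}
\sum_b\sum_{\xi\in X_b}J_b(\xi)\big(g(\xi^b)-g(\xi)\big)=0\qquad\text{for all }g:X\to\R\;.
\end{equation}
For every bond crossing a face of a reservoir in direction $i$, $J_b(X)$ is the mean of $j_i$ over that face. The divergence theorem gives
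\begin{equation}\label{eq:drift}
N^{1-d}\sum_bJ_b(X)\,(z_b)_B\to\int_{\tilde B}(u_1-u_0)\;,\qquad B\in\cR\;.
\end{equation}
By \eqref{eq:harm} and Jensen's inequality, all active bonds satisfy
\begin{equation}\label{eq:harm2}
\sum_{\xi\in X_b}\frac{J_b(\xi)^2}{\min(\mu(\xi),\mu(\xi^b))}\le C\;,
\end{equation}
with $C$ independent of $K$. For bonds between reservoirs the bound is $\|j\|_\infty^2$. There are at most $(dK(1-\sum|Q|)+o(1))N^{d-1}$ such bonds. The number of other boundary bonds is $O(N^{d-1})$, uniformly in $K$. Let $A_*$ denote the right-hand side of \eqref{eq:glue} with $C_\delta=dC_0$. Then
\begin{equation}\label{eq:aN}
A_N:=\sum_b\sum_{\xi\in X_b}\Phi_{b,\xi}\big(J_b(\xi),\mu(\xi),\mu(\xi^b)\big)\le A_*+\frac{C_1}K+o(1)\;,
\end{equation}
with $C_1$ independent of $K$.

\smallskip
\noindent{\bf Step 3: An auxiliary process.}
Consider the following Markov chain $(\xi_t,n_t)$ on $\overline\Sigma$. For each active $b$ and each $\sigma=(\xi,n)$ with $\xi\in X_b$, it jumps
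\[
\sigma\to\sigma^b\ \text{ at rate }\ \frac{NJ_b(\xi)^+}{\mu(\xi)}\;,\qquad\quad\sigma^b\to\sigma\ \text{ at rate }\ \frac{NJ_b(\xi)^-}{\mu(\xi^b)}\;.
\]
Distinguish one reservoir $B_0$. A state is determined by $\xi$ and $n'=(n_B)_{B\ne B_0}$. At the times $h,2h,\dots,1-h$ we \emph{resample}: we keep $n'$ and replace $\xi$ by an independent sample of $\mu$. Put $\bar n_{t,B}=\int_{\tilde B}((1-t)u_0+tu_1)$. Initially $\xi$ has law $\mu$, and $n'$ is independent and uniform on a lattice cube of side $\lceil hN^d\rceil$ within distance $O(1)$ of $N^d\bar n_0'$.

The rates do not depend on $n$. By \eqref{eq:balance}, $\xi_t$ has law $\mu$ at all times. We claim that
\begin{equation}\label{eq:LLN}
\limsup_{N\to\infty}\E\sup_{0\le t\le1}|N^{-d}n_t-\bar n_t|^2\le Ch\;.
\end{equation}
Let $Y_l$ be the number of jumps across boundary bonds in the $l$-th time interval, and $Z_l$ the resulting change of $n$. Owing to the resampling, the pairs $(Y_l,Z_l)$ are independent and identically distributed. By \eqref{eq:harm2}, the total rate of these jumps has $L^2(\mu)$-norm at most $CN^d$. Decomposing $Y_l$ into its compensator and a martingale, we get for large $N$
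\[
\E Y_l^2\le Ch^2N^{2d}+ChN^d\le Ch^2N^{2d}\;.
\]
Since $|Z_l|\le2Y_l$, Doob's inequality gives
\[
\E\max_lY_l^2+\E\max_l\Big|\sum_{l'\le l}(Z_{l'}-\E Z_{l'})\Big|^2\le ChN^{2d}\;.
\]
By \eqref{eq:drift}, $N^{-d}\E Z_l\to h(\bar n_1-\bar n_0)$. By (R2), each resampling changes $n_{B_0}$ by $o(N^d)$ in $L^2$, and $N^{-d}n_0=\bar n_0+O(h)+o(1)$ in $L^2$. This proves \eqref{eq:LLN}.

We now \emph{freeze} the process forever just before the first jump or resampling that would take it out of $\Sigma$. If it starts outside $\Sigma$, we freeze it at an arbitrary fixed point of $\Sigma$. Since $2\delta\le u_0,u_1\le1-2\delta$, freezing has probability at most $Ch+o(1)$ by \eqref{eq:LLN}.

Let $\bar p_t\in\cP(\Sigma)$ be the law of the modified process, and $p_t\le\bar p_t$ its part which is not yet frozen. Write $p_t(\sigma)=\mu(\xi)\rho_t(\sigma)$, with $\rho_t=0$ outside $\Sigma$. Then
\begin{equation}\label{eq:sub}
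\sum_n\rho_t(\xi,n)\le1\qquad\text{for all }\xi\in X\;.
\end{equation}
Between resampling times we have $\ddt\bar p_t+N\dive F_t=0$, where for $\sigma,\sigma^b\in\Sigma$
\[
F_{t,b}(\sigma)=J_b(\xi)^+\rho_t(\sigma)-J_b(\xi)^-\rho_t(\sigma^b)\;.
\]

\smallskip
\noindent{\bf Step 4: The action of the process.}
Let $V=N^{d(|\cR|-1)}$. For each $\xi$ there are at most $V$ states $(\xi,n)\in\Sigma$. The quantity $S_t=\sum_\sigma\mu(\xi)\rho_t(\sigma)^2$ satisfies $S_0\le C(h)/V$. By Jensen's inequality it does not increase at resampling times.

Let $Nr(\sigma,\sigma')/\mu(\xi)$ denote the jump rate from $\sigma$ to $\sigma'$ on $\overline\Sigma$. By \eqref{eq:balance}, $\sum_{\sigma'}r(\sigma,\sigma')=\sum_{\sigma'}r(\sigma',\sigma)$. Between resampling times we therefore have
\[
\ddt S_t=2N\sum_{\sigma,\sigma'}r(\sigma,\sigma')\rho_t(\sigma)\big(\rho_t(\sigma')-\rho_t(\sigma)\big)=-N\sum_{\sigma,\sigma'}r(\sigma,\sigma')\big(\rho_t(\sigma')-\rho_t(\sigma)\big)^2\;.
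\]
Consequently
\begin{equation}\label{eq:diss}
\int_0^1\sum_{b,\sigma}|J_b(\xi)|\,\big(\rho_t(\sigma^b)-\rho_t(\sigma)\big)^2\dd t\le\frac{C(h)}{NV}\;.
\end{equation}

Split $F_t=F_t'+F_t''$, with $F'_{t,b}(\sigma)=J_b(\xi)\min(\rho_t(\sigma),\rho_t(\sigma^b))$. By monotonicity and homogeneity of $\Phi_{b,\xi}$ and by \eqref{eq:sub},
\[
\tilde\cA(p_t,F_t')\le A_N\;.
\]
The remainder satisfies $|F''_{t,b}(\sigma)|\le|J_b(\xi)|\,|\rho_t(\sigma^b)-\rho_t(\sigma)|$. We carry it on a small measure which does not depend on time. Let $w_b=N^{-d}$ for interior bonds and $w_b=N^{1-d}$ for boundary bonds, and set
\[
p^*:=\frac1{V\sqrt N}\sum_b\ \sum_{\sigma:\ \sigma,\sigma^b\in\Sigma}w_b|J_b(\xi)|\,(\delta_\sigma+\delta_{\sigma^b})\;.
\]
We have $\sum_bw_b\le C$, and $|J_b|(X)\le C$ by \eqref{eq:harm2}. Hence $p^*$ has mass $O(N^{-1/2})$. Since $\Phi_{b,\xi}(z,s,t)\le Cw_bz^2/\min(s,t)$, estimate \eqref{eq:diss} gives
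\[
\int_0^1\tilde\cA(p^*,F_t'')\dd t\le CV\sqrt N\cdot\frac{C(h)}{NV}\to0\;.
\]
By subadditivity and monotonicity,
\begin{equation}\label{eq:total}
\int_0^1\tilde\cA(\bar p_t+p^*,F_t)\dd t\le A_N+o(1)\;.
\end{equation}

\smallskip
\noindent{\bf Step 5: Concatenation.}
On each time interval $I=[lh,(l+1)h)$, the pair $(L\bar p_t+Lp^*,\bar F_t)$ solves \eqref{eq:ce} by \eqref{eq:lift}. Divide it by its constant mass $1+o(1)$, and use the last assertion of Lemma \ref{lem:sort} at the endpoints. This gives
\[
\WN\big(L\bar p_{lh},L\bar p_{(l+1)h-}\big)\le\Big(h\int_I\tilde\cA(\bar p_t+p^*,F_t)\dd t\Big)^{1/2}+o(1)\;.
\]
By Cauchy--Schwarz and \eqref{eq:total}, these distances sum to at most $A_N^{1/2}+o(1)$.

At a resampling time, couple the configurations before and after through the process, taking them equal if the process is frozen. Fix any $K'$. By (R2) in the cubes, and the law of large numbers for uniform configurations in the reservoirs, the two particle numbers in each $K'$-box differ by $o(N^d)$ in probability. Lemma \ref{lem:sort} with $K'$ arbitrarily large shows that $\WN(L\bar p_{lh-},L\bar p_{lh})\to0$.

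Finally, let $t\in\{0,1\}$ and $\eta^N\to u_t$. By \eqref{eq:LLN}, (R2) and the bound on the probability of freezing, the particle numbers in the $K$-boxes under $L\bar p_t$ differ from those of $\eta^N$ by at most $(C\sqrt h+o(1))N^d$ in mean. Lemma \ref{lem:sort} gives $\limsup_N\WN(\delta_{\eta^N},L\bar p_t)\le C_2/K+Ch^{1/4}$, with $C_2$ independent of $K$.

Adding these bounds and using \eqref{eq:aN}, we arrive at
\[
\oD(u_0,u_1)\le\Big(A_*+\frac{C_1}K\Big)^{1/2}+\frac{2C_2}K+Ch^{1/4}\;.
\]
Let $h\to0$ and then $K\to\infty$.
\end{proof}

\subsection{Conclusion of the argument}\label{sec:end}

Recall that compact metric spaces $(X_N,d_N)$ converge to $(X,d)$ in the Gromov--Hausdorff sense if there are $\eps_N\to0$ and maps $X\to X_N$ which change distances by at most $\eps_N$ and have $\eps_N$-dense image.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\noindent{\bf The inequality $\oD\le\sD$.}
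Let $(u,j)$ be a smooth solution of the continuity equation with $u_0\in\cM_m$ and $0<u<1$, and take $(u',j')$ from Lemma \ref{lem:laminate}. Let $0=t_0<\dots<t_n=1$ include the time coordinates of all vertices of the cubes $R$, and put $s_l=t_l-t_{l-1}$.

Apply Proposition \ref{prop:glue} to the profiles $u'_{t_{l-1}}$, $u'_{t_l}$ and the field $\int_{t_{l-1}}^{t_l}j'\dd t$. For $\cQ$ take the spatial sections of the cubes $R$ which span this time interval, with the regular flows $(\mu^R,s_lJ^R)$. We obtain
\[
\oD(u_0,u_1)^2\le\sum_l\frac{\oD(u'_{t_{l-1}},u'_{t_l})^2}{s_l}\le\iint f(u,j)+\eps+C_\delta M^2\gamma\;.
\]
Letting $\gamma\to0$ and then $\eps\to0$ gives $\oD(u_0,u_1)^2\le\iint f(u,j)$.

Given a general solution, extend it by $(u_0,0)$ for $t<0$ and by $(u_1,0)$ for $t>1$. Mollify it in space and time at scale $s$, rescale $[-s,1+s]$ to $[0,1]$, and take the convex combination with $(m,0)$ of weight $s$. The result is smooth and strictly between $0$ and $1$. By Jensen's inequality its action is at most $1+2s$ times the original one. Its endpoints converge to $u_0$ and $u_1$ as $s\to0$. Since $\oD$ is continuous, $\oD\le\sD$.

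\smallskip
\noindent{\bf Convergence of the distances.}
Let $\mu_0^N\to P_0$ and $\mu_1^N\to P_1$, and let $(u,v)$ be an optimal coupling for $\bW(P_0,P_1)$. By Skorokhod's theorem and gluing, there are random configurations $\eta^N$, $\zeta^N$ with laws $\mu_0^N$, $\mu_1^N$ such that $\eta^N\to u$ and $\zeta^N\to v$ almost surely. The diameters are bounded, so \eqref{eq:coupling} and Fatou's lemma give
\[
\limsup_N\WN(\mu_0^N,\mu_1^N)^2\le\E\,\oD(u,v)^2\le\bW(P_0,P_1)^2\;.
\]
Together with Proposition \ref{prop:lower} this proves \eqref{eq:conv}.

\smallskip
\noindent{\bf Gromov--Hausdorff convergence.}
Fix a metric on the compact space $\cP(\cM)$. For $P\in\cP(\cM_m)$ choose $\iota_N(P)\in\cP(\Omega_N)$ whose law of the empirical profile is closest to $P$. Finitely supported measures are dense and are limits of sequences $\mu^N$. By compactness, the distance from $P$ to this law therefore tends to zero uniformly in $P$.

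If $P_N\to P$ and $P_N'\to P'$ along a subsequence, then $\WN(\iota_N(P_N),\iota_N(P_N'))$ and $\bW(P_N,P_N')$ both tend to $\bW(P,P')$. Hence the distortion of $\iota_N$ tends to zero. Any sequence $\mu^N\in\cP(\Omega_N)$ has a subsequence converging to some $P\in\cP(\cM_m)$, and along it $\WN(\mu^N,\iota_N(P))\to0$. Hence the image of $\iota_N$ is $o(1)$-dense.
\end{proof}

\section{The simple exclusion process}\label{sec:ssep}

In this section all rates equal $1$. Except in Section \ref{sec:sine}, $\theta$ is the logarithmic mean.

\subsection{Comparison with the hydrodynamic metric}

\begin{proof}[Proof of Theorem \ref{thm:ssep}(i)]
Fix $0<a<1$ and $j\ne0$, and write $\chi=\chi(a)$. We perturb the Bernoulli flow by a weak repulsion. On the block $B=\{0,1\}^d\subset\Z^d$ consider, for small $\eps$, the probability measure
\[
\nu^\eps=\Big(1-\eps\sum_{\text{bonds }(x,y)\subset B}(\eta_x-a)(\eta_y-a)\Big)\nu_a\;.
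\]
Let $\mu^\eps$ be the product of its copies on the blocks $B+2v$, $v\in\Z^d$. Every site has density $a$. For a bond $(x,y)$, the probability $\mu^\eps(\eta_x\ne\eta_y)$ equals $2\chi+2\eps\chi^2$ if the bond lies in a block, and $2\chi$ otherwise.

Let $B'=B+2e_i$ and consider the signed measure
\[
\lambda_i^\eps=\big(\eta(B)-\eta(B')\big)\,\nu^\eps\otimes\nu^\eps\qquad\text{on }\{0,1\}^{B\cup B'}\;.
\]
By symmetry it has mass zero on each level set of $\eta(B\cup B')$. These sets are connected by exchanges within $B\cup B'$, so $\lambda_i^\eps$ is the divergence of a flow $G_i^\eps$ on these bonds.

The flow $\one_{E_b}\nu_a$ on a single bond $b=(x,y)$ has divergence $(\eta_x-\eta_y)\nu_a$. We may thus take for $G_i^0$ the sum of these flows over the bonds $(x,x+e_i)$ and $(x+e_i,x+2e_i)$ with $x\in B$. Applying a fixed linear right inverse of the divergence to $\lambda_i^\eps-\lambda_i^0$, we choose $G_i^\eps$ to be polynomial in $\eps$.

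Tensorise $G_i^\eps$ with $\nu^\eps$ on all other blocks, and sum its translates by $2\Z^d$. The resulting flow $J^{i,\eps}$ is divergence-free. Indeed, its divergence tested against a local $g$ equals
\[
\sum_v\Big(\operatorname{Cov}_{\mu^\eps}\big(g,\eta(B+2v)\big)-\operatorname{Cov}_{\mu^\eps}\big(g,\eta(B+2v+2e_i)\big)\Big)=0\;.
\]
At $\eps=0$ it equals $2\,\one_{E_b}\nu_a$ on every bond in direction $i$, and vanishes on the other bonds. Hence there are smooth coefficients $s_i(\eps)$, with $s_i(0)=j_i/(2\chi)$, such that the current of $J^\eps=\sum_is_i(\eps)J^{i,\eps}$, averaged over a period, equals $j$.

The average of $(\mu^\eps,J^\eps)$ over translations is a stationary flow. By convexity,
\[
f(a,j)\le A(\eps):=2^{-d}\sum_{i=1}^d\ \sum_{b=(x,x+e_i),\ x\in B}\ \int_{E_b}\Phi\big(\mathrm dJ_b^\eps,\mathrm d\mu^\eps,\mathrm d(\mu^\eps)^b\big)\;.
\]
The measures $J_b^\eps$ and $(\mu^\eps)^b$ have local densities with respect to $\mu^\eps$, so $A$ is a finite sum of smooth functions. At $\eps=0$ we have $J_b^0=(j_i/\chi)\one_{E_b}\nu_a$ and $A(0)=|j|^2/\chi$. Both partial derivatives of $\theta$ equal $\frac12$ on the diagonal. The derivative at $\eps=0$ of the integral indexed by $b=(x,y)$ is therefore the derivative of
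\[
\frac{2j_i}\chi\,J_b^\eps(\Omega)-\frac{j_i^2}{2\chi^2}\,\mu^\eps(\eta_x\ne\eta_y)\;.
\]
The first terms sum to a constant, since the current is fixed. Half of the bonds in each direction lie in a block. Thus $A'(0)=-\frac12|j|^2<0$, and $f(a,j)<|j|^2/\chi(a)$.

Now let $u_0\ne u_1$, and let $(u,j)$ be a minimiser for $\sD_\chi(u_0,u_1)$. The set where $j\ne0$ has positive measure, and $0<u<1$ almost everywhere on it. Hence $\sD(u_0,u_1)<\sD_\chi(u_0,u_1)$. By compactness, $(\cM_m,\sD)$ has strictly smaller diameter than $(\cM_m,\sD_\chi)$. A Wasserstein space has the same diameter as its base, so the two Wasserstein spaces are not isometric.
\end{proof}

\subsection{Negative curvature}

Let $(\mathsf H_s)$ be the semigroup of the process. Its entropic Ricci curvature is the largest $\kappa\in\R$ for which the entropy is $\kappa$-convex along $\cW$-geodesics. We use three facts from \cite{EM12,Ma11}. Any two probability measures are joined by a constant speed $\cW$-geodesic. On strictly positive measures, $\cW$ is the Riemannian distance whose metric tensor is the minimal action. If the curvature is at least $-\kappa$, then $\cW(\mathsf H_s\mu,\mathsf H_s\nu)\le e^{\kappa s}\cW(\mu,\nu)$.

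\begin{proof}[Proof of Theorem \ref{thm:ssep}(ii)]
Suppose that, along a subsequence, the curvature is at least $-\kappa_N$ with $0<\kappa_N\to0$. Choose $s_N\to\infty$ such that $\kappa_Ns_N\to0$ and $s_N/N^2\to0$. Fix $u_0\ne u_1$ in $\cM_m$, and let $(\mu_t^N)$ be constant speed geodesics with $\mu_0^N\to\delta_{u_0}$ and $\mu_1^N\to\delta_{u_1}$. Set
\[
\tilde\mu_t^N:=\frac1{s_N}\int_0^{s_N}\mathsf H_s\mu_t^N\dd s\;.
\]
By the contraction estimate and the convexity of $\WN^2$, this curve of strictly positive measures is Lipschitz with constant $e^{\kappa_Ns_N}\WN(\mu_0^N,\mu_1^N)$. By Theorem \ref{thm:main}, it therefore solves \eqref{eq:ce} with action at most $\sD(u_0,u_1)^2+o(1)$.

The entropy production
\[
I(\mu)=\sum_b\sum_{\eta\in E_b}\Phi\big(\mu(\eta)-\mu(\eta^b),\mu(\eta),\mu(\eta^b)\big)
\]
is convex, and $\int_0^\infty I(\mathsf H_s\mu)\dd s\le\log|\Omega_N|\le N^d$. Using the semigroup as a competitor we get $\WN(\mu,\mathsf H_s\mu)^2\le s/N^2$. In view of \eqref{eq:conv}, the endpoints of $\tilde\mu^N$ still converge to $\delta_{u_0}$ and $\delta_{u_1}$. Furthermore $I(\tilde\mu^N_t)\le N^d/s_N$, so Cauchy--Schwarz gives
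\[
\frac1{N^d}\sum_b\|\tilde\mu_t^N-(\tilde\mu_t^N)^b\|_{\ell^1}\le C\Big(\frac{I(\tilde\mu_t^N)}{N^d}\Big)^{1/2}\le\frac C{\sqrt{s_N}}\;.
\]
Thus \eqref{eq:loceq} holds. Proposition \ref{prop:lower} yields $\sD_\chi(u_0,u_1)\le\sD(u_0,u_1)$, which contradicts part (i).
\end{proof}

\subsection{An explicit formula in one dimension}\label{sec:sine}

For $d=1$ and $0<a<1$, Lemma \ref{lem:f} shows that $f(a,j)=j^2/\chi_\theta(a)$ for an effective mobility $\chi_\theta$. The competitor below is the free fermion ground state, which also describes exclusion conditioned on a very large current \cite{PSS10}.

\begin{proposition}\label{prop:sine}
Let $d=1$. If $\theta(s,t)\ge\sqrt{st}$, in particular for the logarithmic mean, then $\chi_\theta(a)\ge\sin(\pi a)/\pi$. Equality holds for the geometric mean.
\end{proposition}

\begin{proof}
For $k$ particles at positions $0\le x_1<\dots<x_k<L$ on the cycle $\Z/L\Z$, let $\Psi$ be the $\ell^2$-normalisation of $\prod_{p<q}\sin(\pi(x_q-x_p)/L)$. It is positive and translation invariant. It is a constant multiple of $\det(e^{2\pi\mathrm ilx_p/L})_{l,p}$, where $l=-\frac{k-1}2,\dots,\frac{k-1}2$. Hence the sum of $\Psi$ over all configurations reached from $\eta$ by one jump to the right equals $\lambda\Psi(\eta)$, where
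\[
\lambda=\sum_le^{2\pi\mathrm il/L}=\frac{\sin(\pi k/L)}{\sin(\pi/L)}\;.
\]
(For the jump from $L-1$ to $0$, the factor $e^{2\pi\mathrm il}=(-1)^{k-1}$ cancels the sign of the reordering.) The same holds for jumps to the left. The flow $J_b(\eta)=\one_{E_b}(\eta)\Psi(\eta)\Psi(\eta^b)$ is thus divergence-free. Its current per bond is $\lambda/L$, and its action per bond relative to $\mu=\Psi^2$ is at most $\lambda/L$. Let $L\to\infty$ with $k/L\to a$. A weak limit point is a stationary flow with density $a$, current $j=\sin(\pi a)/\pi$ and action at most $j$. This proves the inequality.

Now let $\theta$ be the geometric mean, and let $(\mu,J)$ be a stationary flow with density $a$, current $j$ and finite action $A$. Let $\mu_L$ be the marginal on $\{1,\dots,L\}$. Applying Cauchy--Schwarz on each bond of this interval gives
\[
(L-1)j^2\le A\sum_b\sum_{\xi\in E_b}\sqrt{\mu_L(\xi)\mu_L(\xi^b)}=\frac A2\,\big\langle\sqrt{\mu_L},\mathsf A\sqrt{\mu_L}\big\rangle\;,
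\]
where $\mathsf A$ is the adjacency operator of the graph of configurations. On $k$-particle configurations, $\mathsf A$ is the adjacency operator of the path acting as a derivation on the $k$-th exterior power. Its largest eigenvalue is
\[
\sum_{l=1}^k2\cos\frac{\pi l}{L+1}\le\frac{2(L+1)}\pi\sin\frac{\pi k}{L+1}\;.
\]
The right-hand side is concave in $k$, and $k$ has mean $aL$. Jensen's inequality and $L\to\infty$ give $j^2\le A\sin(\pi a)/\pi$.
\end{proof}

\end{document}
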